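\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\dv}{{\rm div}}
\newcommand{\hq}{/\!/}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
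\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\MS}{\medskip}
\newcommand{\NI}{\noindent}
\newcommand{\proof}[1]{\noindent{\bf Proof#1:\ }}
\newcommand{\QED}{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Symplectomorphism Groups of Ruled Surfaces\\ and Moduli of Vector Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\NI
{\bf Abstract}
We determine the homotopy type of the group $G_\mu$ of smoothly trivial
symplectomorphisms of an $S^2$-bundle over a surface of genus $g\ge 1$, for
both bundles and for every ratio $\mu>0$ of base area to fiber area. The
classifying space $BG_\mu$ is a homotopy quotient of the space of rank $2$
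holomorphic bundles whose degree of instability is less than $\mu$. For
example, if the $S^2$-bundle is nontrivial, $g\ge2$ and $\mu\le 1/2$, then
$G_\mu$ is the loop space of the moduli space of stable bundles with fixed
odd determinant. We deduce McDuff's conjectures on the dependence of
$G_\mu$ on $\mu$ and on its connectedness, with no restriction on $\mu$ or
$g$. We also prove stability within chambers for every closed symplectic
$4$-manifold with $b^+=1$.
\MS

\section{Introduction}

The topology of a symplectomorphism group depends on the cohomology class
of the symplectic form. This is best understood for $S^2\times S^2$.
Gromov~\cite{G} found the homotopy type of the group when the spheres have
equal area, and Abreu~\cite{A} and Abreu--McDuff~\cite{AM} computed its
rational cohomology for every ratio $\mu$ of the areas.
McDuff~\cite[Theorem~1.4]{M} then proved that the homotopy type is constant
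for $\mu\in(k,k+1]$, and that on this interval there is a rational homotopy
class of degree $4k$ which dies when $\mu$ passes $k+1$.

For $\Si_g\times S^2$ she conjectured the same statements, with the degree
$4k+2g$ and possibly only for $k\ge g$. She also conjectured that the
smoothly trivial symplectomorphisms always form a connected group, and
proved this for $\mu>\lfloor g/2\rfloor$. Bu\c se~\cite{B} established the
first conjecture for $k\ge\lfloor g/2\rfloor$, and
Shevchishin--Smirnov~\cite{SS} proved connectedness for the nontrivial
bundle over the torus. The threshold $\lfloor g/2\rfloor$ comes from the
method, which is inflation along $J$-holomorphic curves (see~\cite{CPP}
for a corrected account). To decrease $\mu$ in this way one needs curves of
small slope, and for generic $J$ there are no sections of slope less than
$\lfloor g/2\rfloor$.

In this paper we remove the threshold, and we identify the homotopy type of
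the group in every case. There are two steps. First we replace inflation
by duality: a class fails to tame $J$ only if some positive current
obstructs it, and such a current must contain a curve of negative
self-intersection. So no curves have to be constructed. Second, we match
the resulting stratification of the space of almost complex structures with
the Harder--Narasimhan stratification studied by Atiyah--Bott~\cite{AB}.
The idea of comparing integrable and nonintegrable structures one stratum
at a time is due to Abreu--Granja--Kitchloo~\cite{AGK}, who carried it out
in genus $0$.

\subsection{Statement of main results}

Let $\Si$ be a closed Riemann surface of genus $g\ge1$, let $E\to\Si$ be a
Hermitian bundle of rank $2$ and degree $0$ or $1$, and let
$\pi:M=\PP(E)\to\Si$ be its bundle of lines. Thus $M$ is either the product
or the nontrivial $S^2$-bundle. As an $\SO(3)$-bundle it has a flat
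connection. Hence the round area form of total area $1$ on the fibers
extends to a closed form $\tau$ with $\tau^2=0$. Fix an area form $\si$ on
$\Si$ of total area $1$ and put
$$
\om_\mu=\mu\,\pi^*\si+\tau,\qquad
G_\mu=G_\mu^g=\Symp(M,\om_\mu)\cap\Diff_0(M),\qquad \mu>0 .
$$
Up to scaling and diffeomorphism, these are all the symplectic forms on
$M$: see~\cite{LM}. Let $\Dd_0$ be the identity component of the group of
diffeomorphisms that take fibers to fibers. As in~\cite{M}, there are maps
$G_\mu\to G_{\mu'}\to\Dd_0$ for $\mu<\mu'$, defined up to homotopy. They are
recalled in \S\ref{ss:str}.

Set $\Ll=\{1,2,3,\dots\}$ for the product bundle and
$\Ll=\{\frac12,\frac32,\frac52,\dots\}$ for the nontrivial one. For
$\ell\in\Ll$ write
$$
I_\ell=(\ell-1,\ell\,]\cap(0,\infty),\qquad n(\ell)=4\ell+2g-2 .
$$

\begin{thm}\label{thm:main}
Let $g\ge1$, $\ell\in\Ll$ and $n=n(\ell)$.
\begin{itemize}
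\item[(i)] The homotopy types of $G_\mu$ and $BG_\mu$ are constant for
$\mu\in I_\ell$. Groups belonging to different intervals are not homotopy
equivalent.
\item[(ii)] $G_\mu$ is connected for all $\mu>0$. For $\mu\in I_\ell$ the
map $\pi_i(G_\mu)\to\pi_i(\Dd_0)$ is bijective when $i\le n-3$ and
surjective when $i=n-2$.
\item[(iii)] The kernel of this map in degree $n-2$ dies in $G_{\mu'}$ for
all $\mu'>\ell$. It is infinite cyclic, except that it is finite when
$\ell=\frac12$ and $g\le2$.
\end{itemize}
\end{thm}

For the product bundle and $I_\ell=(k,k+1]$ we have $n-2=4k+2g$. So the
conjectures of~\cite{M} described above hold for all $k\ge0$. By $(ii)$, a
symplectomorphism of $M$ that is smoothly isotopic to the identity is
symplectically isotopic to it. This answers the symplectic isotopy problem
\cite[Problem~14]{MS} for these manifolds.

Theorem~\ref{thm:main} is deduced from the following model. Let $\Cc$ be the
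affine space of $\SO(3)$-connections on the bundle $M$. Each one makes $M$
into a complex ruled surface over $\Si$. After fixing a holomorphic
structure on $\det E$, we can identify $\Cc$ with the space of holomorphic
structures on $E$ that induce it. Let $\Cc_\mu\subset\Cc$ be the set where
every holomorphic section of $M$ has self-intersection $>-2\mu$.
Equivalently, every holomorphic line subbundle $L\subset E$ satisfies
$$
\deg L-\tfrac12\deg E<\mu .
$$
Let $\Gg_0$ be the identity component of the $\SO(3)$ gauge group. Let $\Hh$
be the identity component of the group of $\SO(3)$-bundle automorphisms
that cover holomorphic automorphisms of $\Si$. Then $\Hh=\Gg_0$ if $g\ge2$,
while $\Hh/\Gg_0$ is a $2$-torus if $g=1$. We write $Y\hq K$ for the homotopy
quotient $EK\times_KY$. Throughout, equivalence (written $\simeq$) means
weak homotopy equivalence.

\begin{thm}\label{thm:model}
For both bundles, all $g\ge1$ and all $\mu>0$,
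$$
BG_\mu\simeq\Cc_\mu\hq\Hh .
$$
These equivalences are compatible with increasing $\mu$ and with the maps
to $B\Dd_0\simeq B\Hh$.
\end{thm}

For $\mu$ in the first interval, $\Cc_\mu$ is the set of semistable
structures. Let $R_g=\Hom(\pi_1\Si,\SU(2))$. Let $N_g$ be the moduli space
of stable rank $2$ bundles with fixed determinant of odd degree, a compact
K\"ahler manifold of real dimension $6g-6$. Let $\Aut_0(\Si)$ be the
identity component of the group of holomorphic automorphisms of $\Si$.

\begin{cor}\label{cor:low}
\begin{itemize}
\item[(i)] For the nontrivial bundle and $0<\mu\le\frac12$, we have
$BG_\mu^g\simeq N_g$ if $g\ge2$, and $G_\mu^1\simeq T^2$.
\item[(ii)] For the product bundle and $0<\mu\le1$, there is an equivalence
of spaces
$$
G_\mu^g\simeq\Aut_0(\Si)\times\SO(3)\times\Om R_g .
$$
If $g\ge2$ then $BG_\mu^g\simeq R_g\hq\SO(3)$.
\end{itemize}
\end{cor}

The case $g=1$ of $(ii)$ answers the question in~\cite[\S1.1]{M} about the
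structure of the group of $T^2\times S^2$ for $\mu\le1$.

\begin{cor}\label{cor:coh}
Let $g\ge2$ and $\mu\in I_\ell$. The ring $H^*(BG_\mu^g;\Q)$ is generated by
one class of degree $2$, by $2g$ classes of degree $3$ and by one class of
degree $4$. Its Poincar\'e series is
$$
\frac{(1+t^3)^{2g}-t^{4\ell+2g-2}(1+t)^{2g}}{(1-t^2)(1-t^4)} .
$$
\end{cor}

The first step of the argument does not use the ruling. Let $(X,\om)$ be a
closed connected symplectic $4$-manifold with $b^+=1$, and put
$G_\om=\Symp(X,\om)\cap\Diff_0(X)$. Let $\Pp$ be the component of
$\{a\in H^2(X;\R):a^2>0\}$ containing $[\om]$. Let $\Nn$ be the set of classes
$B\in H_2(X;\Z)$ with $B^2<0$ that are represented by an irreducible
$J$-holomorphic curve, for some $J$ tamed by a deformation of $\om$. Two
classes in $\Pp$ lie in the same {\it chamber} if they are positive on the
same elements of $\Nn$. Chambers are convex but need not be open.

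\begin{thm}\label{thm:gen}
The walls $\{a:a(B)=0\}$, $B\in\Nn$, are locally finite in $\Pp$. If $\om_t$
is a path of symplectic forms starting at $\om$ whose classes stay in one
chamber, then $BG_{\om_t}\simeq BG_\om$ for all $t$. Every class in the
chamber of $[\om]$ is reached by such a path.
\end{thm}

Stability of this kind was proved by Anjos--Li--Li--Pinsonnault~\cite{ALLP}
for rational surfaces of Euler number at most $12$. For blow-ups of
irrational ruled surfaces it was conjectured, and proved in special cases,
by Bu\c se--Li~\cite{BL1,BL2}.
\MS

\NI
{\bf Further Questions}\MS

\NI$\bullet$ Theorem~\ref{thm:gen} neither computes the groups nor says that
they change at every wall. Is there an analog of Theorem~\ref{thm:model}
for blow-ups of $M$, perhaps in terms of parabolic bundles?\MS

\NI$\bullet$ The equivalence $G^g_\mu\simeq\Om N_g$ is obtained indirectly.
Can it be realized as the holonomy of a symplectic connection on the
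universal ruled surface over $N_g$?\MS

{\bf Organization of the paper}
In \S\ref{s:out} we reduce the three theorems to two propositions. The
first is a criterion for a class to tame $J$, and is proved in
\S\ref{s:cyc}. The second compares $\Cc_\mu$ with a space of almost complex
structures, and is proved in \S\ref{s:comp}. In \S\ref{s:gps} we establish
the facts needed about $\Dd_0$ and prove the two corollaries.

\section{Outline of proofs}\label{s:out}

\subsection{The basic idea}

Let $(X,\om)$ be as in Theorem~\ref{thm:gen}. The almost complex structures
that are tamed by some symplectic form make up an open set. Let $\Aa$ be the
component of this set that contains those tamed by $\om$. The forms taming a
given $J$ make up a convex set, and each of them tames all nearby $J$.
Hence the class of any symplectic form taming an element of $\Aa$ lies in
$\Pp$. For $a\in\Pp$, let $\Aa_a$ be the open set of $J\in\Aa$ that are
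tamed by a symplectic form in class $a$.

\begin{lemma}[McDuff]\label{le:sa}
Suppose that $\om'$ has class $a$ and tames $J\in\Aa$. If $\Aa'$ is the
component of $\Aa_a$ containing $J$, then
$BG_{\om'}\simeq\Aa'\hq\Diff_0(X)$.
\end{lemma}
\proof{} Consider the pairs consisting of an element of $\Aa$ and a
symplectic form in class $a$ that tames it. The projections of the space of
pairs to its two factors are equivariant, and are equivalences onto their
images \cite[Lemma~2.1]{M}. By Moser's theorem, the component of $\om'$ in
the space of symplectic forms of class $a$ is $\Diff_0(X)/G_{\om'}$.\QED

The sets $\Aa_a$ are described by the following criterion of
Nakai--Moishezon type.

\begin{prop}\label{prop:key}
Let $J\in\Aa$ and $a\in\Pp$. Then $J\in\Aa_a$ if and only if $a(C)>0$ for
every irreducible $J$-holomorphic curve $C$ with $C\cdot C<0$.
\end{prop}

Criteria of this kind were proved for certain rational surfaces by
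Li--Zhang~\cite{LZ} and Zhang~\cite{Z}. A general one, for compatible forms,
is stated by Wang--Wang--Zhu \cite[Theorem~5.1]{WWZ}, so we claim no
priority for the statement. Their argument builds on~\cite{TWZZ}, some of
whose local estimates have been questioned: see the introduction
to~\cite{O}. In \S\ref{s:cyc} we give a complete proof that is independent
of~\cite{TWZZ,WWZ}, using a method from~\cite{O}.
\MS

\NI
{\bf Proof of Theorem~\ref{thm:gen}}

Let $a$ range over a compact subset of $\Pp$, and fix a norm on
$H_2(X;\R)$. Since $b^+=1$, there is $c>0$ such that $B^2\le-c|B|^2$ whenever
$a(B)=0$. If also $B\in\Nn$, the adjunction inequality gives
$$
c|B|^2\le -B^2\le K\cdot B+2,
$$
where $K$ is the canonical class. Only finitely many integral classes
satisfy this, which proves the first claim.

By Proposition~\ref{prop:key}, the set $\Aa_{[\om_t]}$ is independent of
$t$. Its component that contains the $\om_t$-tame structures is locally
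constant in $t$, because taming is an open condition. Lemma~\ref{le:sa} now
gives the second claim. Finally, let $a$ lie in the chamber of $[\om]$ and
let $J$ be tamed by $\om$. Then $J$ is also tamed by a form $\om'$ in class
$a$, and the segment from $\om$ to $\om'$ is the required path.\QED

\subsection{The stratification}\label{ss:str}

We return to the ruled surface $M$, and write $\Aa_\mu$ for
$\Aa_{[\om_\mu]}$. Let $V=\ker d\pi$. Let $\Ff$ be the space of almost complex
structures that preserve $V$ and induce the given orientations on $V$ and on
$TM/V$. We regard $\Cc$ as a subset of $\Ff$. This inclusion is equivariant
with respect to $\Hh\subset\Dd_0$.

Any $J_0\in\Cc$ defines a global chart
\begin{equation}\label{eq:chart}
J\mapsto Y=(J_0+J)^{-1}(J_0-J),\qquad J=J_0(1-Y)(1+Y)^{-1}
\end{equation}
on $\Ff$. Its image consists of the $J_0$-antilinear endomorphisms $Y$ that
preserve $V$ and induce maps of norm $<1$ on $V$ and on $TM/V$. So $\Ff$ is a
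convex open set in a Fr\'echet space. In this chart $\Cc$ is the linear
subspace $\Om^{0,1}(\Si,\End_0E)$, where the tracefree endomorphisms of $E$
act as vector fields along the fibers.

If $J\in\Ff$ and $v\ne0$, then $\pi^*\si(v,Jv)\ge0$. Equality holds only for
$v\in V$, where $\tau(v,Jv)>0$. Hence $\om_\mu$ tames $J$ for large $\mu$, and
$\Ff\subset\Aa$.

\begin{lemma}\label{le:red}
The map $\Diff_0(M)\times_{\Dd_0}\Ff\to\Aa$, $(\phi,J)\mapsto\phi_*J$, is a
homeomorphism.
\end{lemma}
\proof{} This is a form of the argument in~\cite[\S2.1]{M}. For each
$J\in\Aa$, the $J$-holomorphic spheres in the fiber class $F$ are regular
and are the fibers of a smooth fibration of $M$: see~\cite{M0} and
\cite[Lemma~4.1]{M}. (No bubbling occurs, since $F$ generates $\pi_2(M)$.)
By regularity the fibration varies continuously with $J$. That is, for $J$
near a given $J_1$ there is $\psi_J\in\Diff_0(M)$, continuous in $J$, that
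carries the fibration of $J_1$ to that of $J$. Therefore the image of
$\Diff_0(M)\times\Ff$ is open and closed in $\Aa$, and the map onto it has
local sections. If $\phi_*J=\phi'_*J'$ with $J,J'\in\Ff$, then
$\phi^{-1}\phi'$ takes fibers of $\pi$ to fibers of $\pi$. It lies in
$\Dd_0$ by Lemma~\ref{le:D}.\QED

Let $A\in H_2(M;\Q)$ be the class with $A\cdot F=1$ and $A^2=0$. Then
$\om_\mu(A)=\mu$, $K\cdot A=2g-2$ and $K\cdot F=-2$. The smooth sections of
negative self-intersection lie in the classes $A-\ell F$, $\ell\in\Ll$.

\begin{defn}\rm
Put $\Ff_\mu=\Ff\cap\Aa_\mu$. For $\ell\in\Ll$, let $\Ff^\ell$ be the set of
$J\in\Ff$ for which the image of some smooth section in class $A-\ell F$ is
$J$-holomorphic. Put $\Cc^\ell=\Cc\cap\Ff^\ell$.
\end{defn}

Since $(A-\ell F)\cdot(A-\ell'F)<0$, positivity of intersections shows that
the $\Ff^\ell$ are disjoint, and that the section $s_J$ attached to
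$J\in\Ff^\ell$ is unique.

\begin{lemma}\label{le:neg}
For every $\mu>0$ we have $\Ff_\mu=\Ff-\bigcup_{\ell\ge\mu}\Ff^\ell$. In
particular $\Cc\cap\Ff_\mu=\Cc_\mu$.
\end{lemma}
\proof{} By Proposition~\ref{prop:key}, it suffices to show that for
$J\in\Ff$ an irreducible curve $C$ with $C^2<0$ is a section. We argue as
in~\cite{Z}. Write $[C]=pA+qF$. Since $C$ is not a fiber we have $p\ge1$,
and since $C^2=2pq$ we have $q<0$. The normalization of $C$, of genus $h$
say, maps to $\Si$ with degree $p$. Kneser's inequality for maps of surfaces
and the adjunction inequality give
$$
p(2g-2)\le 2h-2\le C^2+K\cdot C=2q(p-1)+p(2g-2).
$$
Hence $p=1$. So $C$ meets each fiber exactly once and transversally.\QED

The open sets $\Ff_\mu$ therefore increase with $\mu$ and exhaust $\Ff$. We
have $\Ff_\mu=\Ff_\ell$ for $\mu\in I_\ell$, and
$\Ff^\ell=\Ff_{\ell+1}-\Ff_\ell$ is closed in $\Ff_{\ell+1}$. The next result
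is proved in \S\ref{s:comp}.

\begin{prop}\label{prop:comp}
Let $\mu\in I_\ell$ and $n=n(\ell)$. The inclusion $\Cc_\mu\to\Ff_\mu$ is an
equivalence. Both spaces are $(n-2)$-connected, and if $n>2$ then
$\pi_{n-1}(\Cc_\mu)\cong\Z$.
\end{prop}

\NI
{\bf Proof of Theorem~\ref{thm:model}}

By Lemma~\ref{le:red}, $\Aa_\mu=\Diff_0(M)\times_{\Dd_0}\Ff_\mu$. This space is
connected because $n\ge2$. The inclusion $\Hh\to\Dd_0$ is an equivalence by
Lemma~\ref{le:D}. Lemma~\ref{le:sa} and Proposition~\ref{prop:comp} now give
$$
BG_\mu\;\simeq\;\Aa_\mu\hq\Diff_0(M)\;\simeq\;\Ff_\mu\hq\Dd_0
\;\simeq\;\Cc_\mu\hq\Hh .
$$
The maps $G_\mu\to G_{\mu'}\to\Dd_0$ are by definition those induced by
$\Aa_\mu\subset\Aa_{\mu'}\subset\Aa$, where
$\Aa\hq\Diff_0(M)\simeq\Ff\hq\Dd_0\simeq B\Dd_0$. They correspond to the
inclusions $\Cc_\mu\subset\Cc_{\mu'}\subset\Cc$.\QED

\subsection{Topological changes as $\mu$ passes a wall}

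By~\cite[\S\S2,\,9]{AB}, the ring $H^*(B\Gg_0;\Q)$ is free graded
commutative on one generator of degree $2$, on $2g$ of degree $3$ and on one
of degree $4$. Hence $\pi_i(\Hh)\otimes\Q$ has dimension $2g$ for $i=2$,
has dimension $1$ for $i=3$, and vanishes for $i>3$. In two small cases the
proof below uses Corollaries~\ref{cor:low} and~\ref{cor:coh}. These are
derived in \S\ref{s:gps} from Theorem~\ref{thm:model}, without using
Theorem~\ref{thm:main}.
\MS

\NI
{\bf Proof of Theorem~\ref{thm:main}}

The first statement in $(i)$ holds because $\Cc_\mu$ is constant on
$I_\ell$. For $\mu\in I_\ell$, the fibration $\Cc_\mu\to BG_\mu\to B\Hh$ gives
an exact sequence
$$
\pi_{i+1}(\Hh)\to\pi_{i+1}(\Cc_\mu)\to\pi_i(G_\mu)\to\pi_i(\Hh)\to
\pi_i(\Cc_\mu),
$$
whose outer maps are induced by an orbit of $\Hh$. With
Proposition~\ref{prop:comp}, this proves $(ii)$ when $n\ge4$. If $n=2$ then
$(g,\ell)=(1,\frac12)$, and $(ii)$ holds because $G_\mu\simeq T^2$. Applying
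$(ii)$ to a later interval, we find that
\begin{equation}\label{eq:later}
\pi_i(G_{\mu'})\cong\pi_i(\Dd_0)\qquad\mbox{for }\mu'>\ell,\;\; i\le n+1 .
\end{equation}
So the kernel in $(iii)$ dies in $G_{\mu'}$.

For $n\ge4$ this kernel is the cokernel of
$\pi_{n-1}(\Hh)\to\pi_{n-1}(\Cc_\mu)\cong\Z$. If $n\ge6$ this map is zero,
because its domain is a torsion group. It is also zero when
$(g,\ell)=(1,1)$. Indeed, $\pi_3(\Hh)\otimes\Q$ then comes from the constant
gauge transformations, and these fix the trivial connection. In all these
cases the kernel is $\Z$. By~(\ref{eq:later}), the finite ranks of
$\pi_{n-2}(G_\mu)$ and $\pi_{n-2}(G_{\mu'})$ then differ by one. Hence
$G_\mu\not\simeq G_{\mu'}$ for all $\mu'>\ell$.

There remain the cases $\ell=\frac12$, $g\le2$. Here $\pi_3(G_{\mu'})$ has
rank $1$ for $\mu'>\ell$, by~(\ref{eq:later}). If $g=1$ then
$G_\mu\simeq T^2$, so the kernel is trivial and $\pi_3(G_\mu)=0$. If $g=2$
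then $BG_\mu\simeq N_2$ is a simply connected K\"ahler manifold with
Poincar\'e polynomial $1+t^2+4t^3+t^4+t^6$. Through degree $4$, its minimal
model has one generator $x$ of degree $2$, four closed generators $y_i$ of
degree $3$, and four generators of degree $4$ that kill the products
$xy_i$. So $\pi_2(G_\mu)$ has the same rank as $\pi_2(\Dd_0)$, and the cyclic
kernel is finite. Moreover $\pi_3(G_\mu)$ has rank $4$. In both cases
$G_\mu\not\simeq G_{\mu'}$.\QED

\section{Positive cycles}\label{s:cyc}

In this section we prove Proposition~\ref{prop:key}. Let $(X,J)$ be a closed
almost complex $4$-manifold. Fix a Hermitian metric, with Levi-Civita
connection $\nabla$ and fundamental form $\Om=\langle J\cdot,\cdot\rangle$.
Let $\PP(TX)$ be the bundle of complex tangent lines. Its points are written
$\xi,\eta$, and their base points are always called $x,y$ respectively. Let
$r=r(x,y)$ be the distance in $X$, and let $\de=\de(\xi,\eta)$ be the
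distance for some Riemannian metric on $\PP(TX)$. Then $r\le C\de$. For a
$2$-form $\be$, put $\be(\xi)=\be(v,Jv)$, where $v\in\xi$ is a unit vector.

A {\it positive cycle} is a finite positive Borel measure $\la$ on $\PP(TX)$
such that the current $\be\mapsto\int\be(\xi)\,d\la$ vanishes on exact forms.
It has a class $[\la]\in H_2(X;\R)$. Its pushforward $m$ to $X$ is called its
{\it mass}. Every closed $J$-holomorphic curve $C$ defines a positive cycle
$\la_C$. Our aim is the following version of Siu's decomposition.

\begin{prop}\label{prop:siu}
Every positive cycle has the form $\la=\la_0+\sum_ic_i\la_{C_i}$. Here the sum
is at most countable, $c_i>0$, the $C_i$ are irreducible closed
$J$-holomorphic curves, and $\la_0$ is a positive cycle with $[\la_0]^2\ge0$.
\end{prop}

The angular estimate of Lemma~\ref{le:ang}, and the idea of playing it
against a transverse moment by the Cauchy--Schwarz inequality, come from
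the proof of the tamed-to-compatible conjecture in~\cite{O}. There they are
used to show that the part of a current with positive density is closed. We
obtain the angular estimate from a Thom form, and use it to multiply $\la$
by an arbitrary function of its density. This produces integral cycles, to
which regularity theory applies.

Fix a positive cycle $\la$, and let $0<\eps\le\eps_0$, where $\eps_0$ is small
compared with the injectivity radius. The positive constants $c,C$ below
are independent of $\eps$ and of the points considered.

For a vector field $Y$ and a unit vector $v\in\eta$, we have
$d(\iota_Y\Om)(\eta)=\dv_\eta Y+H_\eta(Y)$, where
\begin{align*}
\dv_\eta Y&=\langle\nabla_vY,v\rangle+\langle\nabla_{Jv}Y,Jv\rangle,\\
H_\eta(Y)&=(\nabla_v\Om)(Y,Jv)-(\nabla_{Jv}\Om)(Y,v).
\end{align*}
For any $w$ the endomorphism $J\nabla_wJ$ is skew, so $(\nabla_w\Om)(v,Jv)=0$.
Hence $H_\eta$ vanishes on $\eta$. Writing $Y^\perp$ for the component of $Y$
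normal to $\eta$, we obtain
\begin{equation}\label{eq:var}
\int\bigl(\dv_\eta Y+H_\eta(Y)\bigr)\,d\la(\eta)=0,\qquad
|H_\eta(Y)|\le C|Y^\perp| .
\end{equation}

Choose a smooth nonincreasing function $\chi\ge0$ on $[0,\infty)$ with
support in $[0,1]$ and integral $1/\pi$. In the integrals below, $\chi$ and
$\chi'$ are evaluated at $r^2/\eps^2$. For fixed $x$, let
$W(y)=\frac12\nabla_y(r^2)$ be the radial vector field, and put
$$
\nu_\eps(x)=\eps^{-2}\int\chi\,dm(y),\qquad
D_\eps(x)=2\eps^{-4}\int|\chi'|\,|W^\perp|^2\,d\la(\eta).
$$
The function $\nu_\eps$ is smooth. The next lemma is the usual monotonicity
formula.

\begin{lemma}\label{le:mon}
We have $m(B_\eps(x))\le C\eps^2$. The density
$\nu(x)=\lim_{\eps\to0}m(B_\eps(x))/\pi\eps^2$ exists at every point, and
$\nu_\eps\to\nu$ pointwise and boundedly. Moreover, there is a sequence
$\eps_j\to0$ with $\int D_{\eps_j}\,dm\to0$.
\end{lemma}
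\proof{} Since $\nabla W=1+O(r^2)$, we have
$$
\dv_\eta(\chi W)=\bigl(2+O(r^2)\bigr)\chi
+2\eps^{-2}\chi'\,\bigl(r^2-|W^\perp|^2\bigr).
$$
Also $\eps\,\p_\eps\nu_\eps=-\eps^{-2}\int(2\chi+2\eps^{-2}r^2\chi')\,dm$.
So~(\ref{eq:var}) with $Y=\chi W$ gives
$|\eps\,\p_\eps\nu_\eps-D_\eps|\le C\eps\nu_\eps$, and hence
\begin{equation}\label{eq:mon}
\p_\eps\bigl(e^{C\eps}\nu_\eps\bigr)\ge D_\eps/\eps\ge0 .
\end{equation}
Here $C$ does not depend on $\chi$. Letting $\pi\chi$ tend to the indicator
function of $[0,1)$, we see that $e^{C\eps}\eps^{-2}m(B_\eps(x))$ is
nondecreasing. This gives the bound on $m$ and the existence of $\nu$. The
convergence of $\nu_\eps$ then follows from
$$
\nu_\eps(x)=\int_0^1|\chi'(t)|\,\eps^{-2}m(B_{\eps\sqrt t}(x))\,dt .
$$
Finally, integrating~(\ref{eq:mon}) gives
$\int_0^{\eps_0}\bigl(\int D_\eps\,dm\bigr)\,d\eps/\eps<\infty$, which implies
the last claim.\QED

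\begin{lemma}\label{le:ang}
$$
[\la]^2\;\ge\;c\,\eps^{-4}\iint_{r\le\eps}\de^2\,d\la(\xi)\,d\la(\eta)
\;-\;C\eps^{-2}\int m(B_{2\eps}(x))\,dm(x).
$$
In particular, $\iint_{r\le\eps}\de^2\,d\la\,d\la\le C\eps^4$.
\end{lemma}
\proof{} The connection splits the tangent spaces of the manifold $TX$ into
horizontal and vertical parts. The Mathai--Quillen Thom form~\cite{MQ} of
$TX$ is a sum of terms of vertical degrees $4$, $2$ and $0$, the first of
which is a Gaussian times the vertical volume form ${\rm vol}$. Pull it
back by the map $v\mapsto v/\sqrt{4\eps^2-|v|^2}$, which preserves the
splitting, and extend by zero. The result is a smooth Thom form that
vanishes for $|v|\ge2\eps$ and satisfies
$$
\Theta_\eps=\eps^{-4}\rho(|v|/\eps)\,{\rm vol}+O(\eps^{-2}).
$$
Here $\rho$ is a fixed bounded continuous function that is positive on
$[0,2)$. Let $\Phi(x,y)=\exp_x^{-1}y$. Then $\Phi^*\Theta_\eps$ is Poincar\'e
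dual to the diagonal in $X\times X$, so that
\begin{equation}\label{eq:thom}
[\la]^2=\iint(\Phi^*\Theta_\eps)(\xi\oplus\eta)\,d\la(\xi)\,d\la(\eta).
\end{equation}

Let $\Pi:T_yX\to T_xX$ be parallel transport along the short geodesic for
some unitary connection. The vertical part of $d\Phi$, restricted to
$\xi\oplus\eta$, equals $Q+O(r)$, where $Q(u,w)=\Pi w-u$ is complex linear. Let
$s$ be the sine of the angle between $\xi$ and $\Pi\eta$. The singular values
of $Q$ are $s_1,s_1,s_2,s_2$, with $1\le s_1\le\sqrt2$ and $s_1s_2=s$. Hence
its real determinant is $s^2$, and its $3\times3$ minors are $O(s)$. Since
$\de\le C(s+r)$, it follows that
$$
\det\bigl(Q+O(r)\bigr)\ge s^2-Csr-Cr^2\ge c\,\de^2-C'r^2 .
$$
So the integrand in~(\ref{eq:thom}) vanishes for $r\ge2\eps$, and elsewhere is
at least $c\,\eps^{-4}\rho(r/\eps)\de^2-C\eps^{-2}$. This proves the first
inequality. The second follows from it and Lemma~\ref{le:mon}.\QED

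\begin{lemma}\label{le:closed}
For every bounded Borel function $f\ge0$ on $\R$, the measure $f(\nu)\la$ is a
positive cycle.
\end{lemma}
\proof{} We first estimate the restriction of $d\nu_\eps$ to $\xi$. Let
$v\in\xi$ be a unit vector. Extend it to a vector field $U$ near $x$ by
$\nabla$-parallel transport along radial geodesics. Then
$$
|\nabla U|\le Cr\le C\de,\qquad |U^\perp|\le C\de ,
$$
the latter because $U^\perp$ is smooth in $\eta$ and vanishes at $\eta=\xi$.
The derivative of $r^2$ with respect to $x$ in the direction $v$ is
$-2\langle U,W\rangle$. Therefore
$$
d\nu_\eps(v)=-2\eps^{-4}\int\chi'\,\langle U,W\rangle\,d\la(\eta).
$$
Add to this the identity~(\ref{eq:var}) for $Y=\eps^{-2}\chi U$. The
tangential part of $\langle U,W\rangle$ cancels, leaving
$$
d\nu_\eps(v)=\int\Bigl(-2\eps^{-4}\chi'\,\langle U^\perp,W^\perp\rangle
+\eps^{-2}\chi\,\bigl(\dv_\eta U+H_\eta(U)\bigr)\Bigr)\,d\la(\eta).
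$$
Thus
$$
\bigl\|d\nu_\eps|_\xi\bigr\|\le C\int_{r\le\eps}\eps^{-2}\de\,
\bigl(\eps^{-2}|\chi'|\,|W^\perp|+1\bigr)\,d\la(\eta).
$$
Integrate over $\xi$ and apply the Cauchy--Schwarz inequality.
Lemmas~\ref{le:mon} and~\ref{le:ang} give
\begin{equation}\label{eq:grad}
\int\bigl\|d\nu_\eps|_\xi\bigr\|\,d\la(\xi)\le
C\Bigl(\int D_\eps\,dm\Bigr)^{1/2}+C\eps ,
\end{equation}
and this tends to $0$ along the sequence $\eps_j$.

Now let $f$ be smooth and let $\al$ be a $1$-form. Since $\la$ vanishes on
$d(f(\nu_\eps)\al)$,
$$
\int f(\nu_\eps)\,d\al(\xi)\,d\la=
-\int f'(\nu_\eps)\,(d\nu_\eps\wedge\al)(\xi)\,d\la .
$$
Along $\eps_j$ the right side tends to $0$ by~(\ref{eq:grad}), while the left
side tends to $\int f(\nu)\,d\al(\xi)\,d\la$. So this integral vanishes. The
general case follows by approximating $f$ in $L^1(\nu_*m)$.\QED

We need two results from geometric measure theory.
\begin{itemize}
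\item[(a)] A closed $2$-current of finite mass, whose mass measure has
positive upper $2$-density almost everywhere with respect to itself, is
rectifiable with real multiplicities \cite[Theorem~32.1]{Si}.
\item[(b)] A closed integer rectifiable $2$-current in $X$, whose oriented
tangent planes are almost everywhere complex lines, is a finite sum of
irreducible closed $J$-holomorphic curves with positive integer
multiplicities. This is the theorem of Rivi\`ere--Tian~\cite{RT}, whose
local symplectic hypothesis always holds in dimension $4$. It also follows
from~\cite{DSS}: see \cite[\S4]{DW}.
\end{itemize}

\NI
{\bf Proof of Proposition~\ref{prop:siu}}

For $k\in\Z$, let $Z_k=\{2^k\le\nu<2^{k+1}\}$. By Lemma~\ref{le:closed},
$\la'=\nu^{-1}1_{Z_k}\la$ is a positive cycle. By the Lebesgue--Besicovitch
differentiation theorem, its mass $m'$ has density $\nu^{-1}\nu=1$ at
$m'$-almost every point. The current of $\la'$ is $\vec T\,m'$, where
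$\vec T(x)$ is an average of unit bivectors $v\wedge Jv$, so that
$1/\sqrt2\le|\vec T|\le1$. By (a) this current is rectifiable. In particular
$\vec T\wedge\vec T=0$ almost everywhere. Distinct complex lines have
positive wedge product, so $\vec T(x)$ is the unit bivector of a single
complex line. The multiplicity of the current is then the density of $m'$,
which is $1$.

By (b), $\la'$ is a finite sum of cycles $\la_C$ of distinct irreducible
curves. Now $\nu\la'=1_{Z_k}\la$ is also a cycle, by Lemma~\ref{le:closed}.
Remove from $C$ its singular points and its intersections with the other
curves. On the connected surface that remains, the distributional
derivative of $\nu$ therefore vanishes. So $\nu$ is almost everywhere
constant on each $C$, and $1_{Z_k}\la$ is a finite positive combination of
the $\la_C$.

Summing over $k$, we are left with $\la_0=1_{\{\nu=0\}}\la$, which is again a
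positive cycle. Its mass $m_0$ is at most $m$, so
$\eps^{-2}m_0(B_{2\eps}(x))\to0$ boundedly for $m_0$-almost every $x$. Applying
Lemma~\ref{le:ang} to $\la_0$ and letting $\eps\to0$, we get $[\la_0]^2\ge0$.\QED

\NI
{\bf Proof of Proposition~\ref{prop:key}}

The condition is clearly necessary. Suppose that it holds. If $\la\ne0$ is a
positive cycle with $[\la]^2\ge0$, then a form taming $J$ is positive on
$\la$. So the Poincar\'e dual of $[\la]$ is a nonzero element of the closure
of $\Pp$. Since $b^+=1$, the light cone lemma gives $a([\la])>0$. Together
with the hypothesis and Proposition~\ref{prop:siu}, this shows that $a$ is
positive on every nonzero positive cycle.

We conclude by Sullivan's argument~\cite{Su}. The closed forms in class $a$
define an affine subspace of $C^0(\PP(TX))$. Suppose that it misses the open
cone of strictly positive functions. The Hahn--Banach theorem then gives a
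nonzero positive measure $\la$ that is $\le0$ on this affine subspace. Such a
measure vanishes on exact forms and has $a([\la])\le0$, which is
impossible. Hence some closed form in class $a$ is positive on all complex
lines. It is symplectic and tames $J$.\QED

\section{Comparison with holomorphic bundles}\label{s:comp}

Here we prove Proposition~\ref{prop:comp}. We begin by recalling the
structure of the set $\Cc^{ss}$ of semistable structures, which is $\Cc_\mu$
for $\mu$ in the first interval. The Yang--Mills flow gives an equivariant
deformation retraction of $\Cc^{ss}$ onto the flat connections~\cite{D,R}.
(Passing to Sobolev completions does not affect the homotopy types: see
\cite[\S14]{AB}.) The group $\Gg_0$ is the gauge group of $\SU(E)$ modulo
$\pm1$. Dividing by its based subgroup, which acts freely, we get
\begin{equation}\label{eq:flat}
\Cc^{ss}\hq\Gg_0\simeq
\Bigl\{(a_i,b_i)\in\SU(2)^{2g}:\prod_i[a_i,b_i]=(-1)^{\deg E}\Bigr\}\hq\SO(3).
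\end{equation}
In even degree the right side is $R_g\hq\SO(3)$. In odd degree $\SO(3)$ acts
freely, with quotient $N_g$: see~\cite{NS}. In particular $N_1$ is a point,
since all anticommuting pairs in $\SU(2)$ are conjugate.

\subsection{The strata}

Let $\Gamma_\ell$ be the space of smooth sections of $M$ in class $A-\ell F$.
By obstruction theory, homologous sections are homotopic. So $\Gamma_\ell$ is
connected.

\begin{lemma}\label{le:strata}
The map $\Ff^\ell\to\Gamma_\ell$, $J\mapsto s_J$, and its restriction to
$\Cc^\ell$ are equivalences. Hence so is the inclusion $\Cc^\ell\to\Ff^\ell$.
\end{lemma}
\proof{} We first check continuity. Let $J_i\to J$ in $\Ff^\ell$. By Gromov
compactness, any subsequence of the $s_{J_i}$ has a further subsequence
converging to a stable map of genus $g$. By positivity of intersections
with the fibers, its nonconstant components are a section in some class
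$A-\ell'F$ with $\ell'\ge\ell$, and covers of fibers of total degree
$\ell'-\ell$. Since $J\in\Ff^\ell$, we have $\ell'=\ell$ and the section is
$s_J$. This component already has genus $g$, so stability rules out constant
components. Therefore $s_{J_i}\to s_J$ smoothly.

If a section $s'$ is close to $s$, rotating each fiber along the short arc
from $s$ to $s'$ gives an element of $\Gg_0$ that depends continuously on
$s'$. So $\Gg_0$ acts transitively on $\Gamma_\ell$, with local sections. Our
two maps are equivariant, and are therefore locally trivial bundles.

The fiber over $s$ in $\Cc^\ell$ consists of the structures for which a given
line subbundle of $E$ is holomorphic. This is a nonempty affine space. Take
the center $J_0$ of the chart~(\ref{eq:chart}) in it. The fiber over $s$ in
$\Ff^\ell$ then consists of those $Y$ in the chart that preserve the tangent
bundle of $s(\Si)$, and so is convex.\QED

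The codimension in the next lemma was found in~\cite[\S2.2]{M}. We also need
to know that $\Cc$ is transverse to the strata.

\begin{lemma}\label{le:slice}
Let $J_1\in\Ff^\ell$ and $n=n(\ell)$. On a neighborhood of $J_1$ in $\Ff$ there
is a smooth submersion $\ka$ to $\R^n$ whose zero set is the part of
$\Ff^\ell$ in that neighborhood. If $J_1\in\Cc^\ell$, then $\ka|_\Cc$ is also a
submersion near $J_1$.
\end{lemma}
\proof{} Let $s_1=s_{J_1}$ and $V_1=s_1^*V$. Identify a neighborhood of
$s_1(\Si)$ fiberwise with $V_1$, so that nearby sections of $M$ become
sections $s$ of $V_1$. Along $s$, an element $J\in\Ff$ induces complex
structures $j_{J,s}$ on $T\Si\cong s^*(TM/V)$ and $i_{J,s}$ on $V_1\cong s^*V$.
The form
$$
ds+J\circ ds\circ j_{J,s}
$$
takes values in $V_1$ and is antilinear for these structures. It vanishes
exactly when the image of $s$ is $J$-holomorphic. Let $\Psi(J,s)$ be its
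antilinear part for the fixed structures $j_{J_1,0}$ and $i_{J_1,0}$. Near
$(J_1,0)$, taking this part does not change the zero set.

Regard $\Psi(J,\cdot)$ as a map from $C^{1,\al}(V_1)$ to
$C^\al(\Lambda^{0,1}\otimes V_1)$. Its derivative $D$ at $(J_1,0)$ is a real
linear Cauchy--Riemann operator on a line bundle of degree $-2\ell<0$. By the
similarity principle $D$ is injective. By Riemann--Roch its cokernel has
dimension $-2(-2\ell+1-g)=n$. Choose a complement $O\cong\R^n$ to its image.
Apply the implicit function theorem, with $J$ in the $C^k$ completions of
$\Ff$. For $J$ near $J_1$ it gives a unique small $s(J)$, depending smoothly
on $J$, such that $\Psi(J,s(J))\in O$. Put
$$
\ka(J)=\Psi(J,s(J)).
$$
If $\ka(J)=0$, then $s(J)$ is smooth by elliptic regularity, so $J\in\Ff^\ell$.
Conversely, if $J\in\Ff^\ell$ is close to $J_1$, then $s_J$ is close to $s_1$
by the continuity proved above. Hence $s_J=s(J)$ and $\ka(J)=0$.

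Now vary $J_1$ by an antilinear map $b:TM/V\to V$. This leaves $i$ and $j$
unchanged, so $d\ka(b)$ is the class of $b\circ ds_1\circ j$ in
${\rm coker}\,D\cong O$. Every smooth $(0,1)$-form with values in $V_1$ arises in
this way, so $d\ka$ is onto. If $J_1\in\Cc^\ell$, then $s_1$ corresponds to a
line subbundle $L$, and $V_1=\Hom(L,E/L)$. The bundle map
$\End_0E\to\Hom(L,E/L)$ is onto. Hence every smooth $(0,1)$-form already
arises from a $b$ tangent to $\Cc$.\QED

Choose an $n$-dimensional subspace on which $d\ka$ is invertible, taking it
tangent to $\Cc$ if $J_1\in\Cc^\ell$, and let $Z$ be a closed complement. By the
inverse function theorem with parameters, $\ka$ and the projection to $Z$ form
a chart. So the pair $(\Ff,\Ff^\ell)$ is locally homeomorphic to
$(Z\times\R^n,Z\times0)$. At points of $\Cc^\ell$, the subset $\Cc$ corresponds to
$Z'\times\R^n$ for a linear subspace $Z'\subset Z$. At these points $D$ is
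complex linear, so the normal bundle of $\Cc^\ell$ is complex, with fiber
$H^1(\Si,\Hom(L,E/L))$.

\subsection{The open sets}

\NI
{\bf Proof of Proposition~\ref{prop:comp}}

We may assume that $\mu=\ell$. Below, $k$ ranges over $\Ll$.
\MS

\NI
{\it Step 1: Connectivity.} A smooth map of a disc into $\Ff_{k+1}$, with
boundary in $\Ff_k$, can be made transverse to $\Ff^k$ by a small perturbation
relative to the boundary. Indeed, by compactness and Lemma~\ref{le:slice} a
finite dimensional family of perturbations suffices, and Sard's theorem
applies. Now a smooth $i$-sphere in $\Ff_\ell$ bounds a disc in the convex set
$\Ff$, and this disc lies in some $\Ff_{k+1}$. If $i\le n-2$, we can push it off
$\Ff^k,\Ff^{k-1},\dots,\Ff^\ell$ in turn. So $\Ff_\ell$ is $(n-2)$-connected. The
same argument applies to $\Cc_\ell$.
\MS

\NI
{\it Step 2: Homology.} All our spaces are metrizable and locally
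contractible, so their sheaf and singular cohomology agree. Fix constant
coefficients, and consider the local cohomology sheaves of $\Ff_{k+1}$ with
supports in $\Ff^k$. By the product charts above, they vanish except in degree
$n(k)$, where we get the orientation system ${\mathfrak o}$ of the normal bundle.
The same holds for $\Cc^k\subset\Cc_{k+1}$, and restriction identifies the two
orientation systems over $\Cc^k$. This gives a commutative diagram of Thom
isomorphisms
$$
\begin{array}{ccc}
H^i(\Ff_{k+1},\Ff_k)&\cong&H^{i-n(k)}(\Ff^k;{\mathfrak o})\\
\downarrow&&\downarrow\\
H^i(\Cc_{k+1},\Cc_k)&\cong&H^{i-n(k)}(\Cc^k;{\mathfrak o}).
\end{array}
$$
The right hand map is an isomorphism by Lemma~\ref{le:strata}. As this holds
over every field, $(\Cc_{k+1},\Cc_k)\to(\Ff_{k+1},\Ff_k)$ is an isomorphism on
integral homology. The exact sequences of triples and a direct limit give
$H_*(\Cc,\Cc_\ell)\cong H_*(\Ff,\Ff_\ell)$. Since $\Cc$ and $\Ff$ are contractible,
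$\Cc_\ell\to\Ff_\ell$ is an isomorphism on integral homology.
\MS

\NI
{\it Step 3: The case $n\ge4$.} Both spaces are simply connected, so the
inclusion is an equivalence by Whitehead's theorem. The stratum $\Cc^\ell$ is
connected and cooriented, and the later strata have codimension at least
$n+4$. Hence the Hurewicz and Thom isomorphisms give
$$
\pi_{n-1}(\Cc_\ell)\cong H_n(\Cc,\Cc_\ell)\cong H_n(\Cc_{\ell+1},\Cc_\ell)\cong\Z .
$$

\NI
{\it Step 4: The case $n=2$.} Here $g=1$ and $\ell=\frac12$. By Step~2 and the
Serre spectral sequence, the map
$$
\Cc_\ell\hq\Gg_0\to\Ff_\ell\hq\Gg_0
$$
is an isomorphism on homology. By~(\ref{eq:flat}), its domain is equivalent
to the point $N_1$. We claim that its target is simply connected.

By Step~1, $\Ff_{\ell+1}$ is simply connected. Making discs transverse to
$\Ff^\ell$, we see that $\pi_1(\Ff_\ell)$ is normally generated by the small
circles linking $\Ff^\ell$. Since $\Ff^\ell$ is connected, one such circle
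suffices. By Lemma~\ref{le:slice} we can choose it in $\Cc_\ell$, and it then
contracts in $\Cc_\ell\hq\Gg_0$. So the map
$\pi_1(\Ff_\ell)\to\pi_1(\Ff_\ell\hq\Gg_0)$ is trivial. It is also onto, because
$\Gg_0$ is connected. This proves the claim.

Both homotopy quotients are therefore weakly contractible. Comparing their
fibrations over $B\Gg_0$, we find that $\Cc_\ell\to\Ff_\ell$ is an
equivalence.\QED

\section{The groups $G_\mu^g$}\label{s:gps}

\subsection{The groups $\Dd_0$ and $\Hh$}

The following lemma was used in \S\ref{ss:str}. For the product bundle it is
contained in~\cite[\S5.1]{M}.

\begin{lemma}\label{le:D}
The inclusion $\Hh\to\Dd_0$ is an equivalence. Every element of $\Diff_0(M)$
that takes fibers to fibers lies in $\Dd_0$.
\end{lemma}
\proof{} The inclusions $\SO(3)\to\Diff^+(S^2)$ and $\Aut_0(\Si)\to\Diff_0(\Si)$
are equivalences, by Smale~\cite{Sm} and Earle--Eells~\cite{EE}. Consider
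the $\SO(3)$-bundle automorphisms covering $\Aut_0(\Si)$, and the orientation
preserving bundle diffeomorphisms covering $\Diff_0(\Si)$. By the five lemma
the inclusion of the first group in the second is an equivalence. Passing to
identity components gives the first claim.

Let $\phi\in\Diff_0(M)$ take fibers to fibers. Since $\pi$ has a section, the
induced diffeomorphism of $\Si$ is homotopic, and hence isotopic, to the
identity. After multiplying $\phi$ by an element of $\Dd_0$, we may therefore
assume that it is an $\SO(3)$ gauge transformation. Its mapping torus
$M_\phi$ is then an $S^2$-bundle over $\Si\times S^1$ with second
Stiefel--Whitney class $w+u\cup\theta$. Here $w$ is the class of the bundle
$M$, $\theta$ generates $H^1(S^1;\Z/2)$, and $u\in H^1(\Si;\Z/2)$ is the
obstruction to lifting $\phi$ to $\SU(E)$. If $u=0$ then $\phi\in\Gg_0$. So it
suffices to show that $u=0$.

Let $\phi_t$ be an isotopy from the identity to $\phi$. The maps
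$\pi\circ\phi_t$ define a map $M\times S^1\to\Si$, which sends the circle
factor to a central element of $\pi_1(\Si)$. If $g\ge2$ this element is
trivial. If $g=1$ we make it trivial by multiplying $\phi_t$ by a path in
$\Hh$ that covers a suitable loop of translations. This replaces $\phi$ by
another gauge transformation in the same coset of $\Dd_0$.

The isotopy gives a diffeomorphism $M\times S^1\cong M_\phi$. As $\Si$ is
aspherical, the two projections to $\Si\times S^1$ are now homotopic. The
base is parallelizable, so $w_2$ of the total space is the pullback both of
$w$ and of $w+u\cup\theta$. Pullback is injective, because
$M\times S^1\to\Si\times S^1$ has a section. Hence $u=0$.\QED

\subsection{Calculations}

\NI
{\bf Proof of Corollary~\ref{cor:low}}

Here $\Cc_\mu=\Cc^{ss}$, and Theorem~\ref{thm:model} gives a fibration
$$
\Cc^{ss}\hq\Gg_0\to BG_\mu\to B(\Hh/\Gg_0).
$$
For the nontrivial bundle the fiber is $N_g$, by~(\ref{eq:flat}). If $g\ge2$
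the base is a point. If $g=1$ the fiber is a point and the base is $BT^2$.
This proves $(i)$.

For the product bundle we have $\Hh=\Gg_0\rtimes\Aut_0(\Si)$, and the fiber is
$R_g\hq\SO(3)$. The trivial connection is fixed by $\Aut_0(\Si)$, and the
trivial representation is fixed by $\SO(3)$. So both the fibration above and
the fibration $R_g\to R_g\hq\SO(3)\to B\SO(3)$ have sections. They therefore
split as products after looping, which proves $(ii)$.\QED

\NI
{\bf Proof of Corollary~\ref{cor:coh}}

By Theorem~\ref{thm:model} we must compute the $\Gg_0$-equivariant cohomology
of $\Cc_\ell$. We follow Atiyah--Bott~\cite{AB}. The stabilizer in $\Gg_0$ of a
section is $\Map(\Si,S^1)/\{\pm1\}$. Hence Lemma~\ref{le:strata} gives
$$
\Cc^k\hq\Gg_0\simeq\Gamma_k\hq\Gg_0\simeq\CP^\infty\times T^{2g}.
$$
At a split holomorphic structure, the constant circle acts with nonzero
weight on the normal space $H^1(\Si,\Hom(L,E/L))$. So the equivariant Euler
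class of the normal bundle is not a zero divisor in rational cohomology,
and the equivariant Thom--Gysin sequences break into short exact sequences.
It follows that $H^*(B\Gg_0;\Q)\to H^*(BG_\mu;\Q)$ is onto, which gives the
generators. It also follows that the Poincar\'e series of $BG_\mu$ is
$$
\frac{(1+t^3)^{2g}}{(1-t^2)(1-t^4)}\;-\;
\sum_{k\in\Ll,\;k\ge\ell}t^{n(k)}\,\frac{(1+t)^{2g}}{1-t^2}.
$$
Since $n(k+1)=n(k)+4$, this is the stated expression.\QED

\end{document}
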